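\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\def\ZFC{\mathsf{ZFC}}
\def\CH{\mathsf{CH}}
\def\GCH{\mathsf{GCH}}
\def\FF{\mathsf{FF}}
\def\P{\mathbb P}
\def\cc{2^{\aleph_0}}
\def\mfd{\mathfrak d}
\def\mfi{\mathfrak i}
\def\mfr{\mathfrak r}
\def\mfu{\mathfrak u}
\def\I{\mathcal I}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\K{\mathcal K}
\def\U{\mathcal U}
\def\B{\mathcal B}
\def\fil{\mathrm{fil}}
\def\Fn{\mathrm{Fn}}
\def\res{{\upharpoonright}}
\def\sd{\mathbin{\triangle}}

\begin{document}

\title{Selective Independent Families and the Cofinality of $\mfi$}
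\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is consistent with $\ZFC$ that $\mfr=\mfi=\aleph_\omega$ and that there is a selective independent family of size $\aleph_\omega$. Thus the independence number and the reaping number can have countable cofinality, and $\mfr<\mfr_\sigma$ is consistent. The same forcing gives a selective independent family of size $\mfr=\mfi=\kappa$ together with $\cc=\mu$, for arbitrary uncountable $\kappa\leq\mu$ with $\mu$ of uncountable cofinality. For $\mu\geq\aleph_{\omega_1}$ the preparation of the ground model uses an inaccessible cardinal.
\end{abstract}

\maketitle

\section{Introduction}

For $\I\subseteq[\omega]^\omega$ let $\FF(\I)$ be the set of finite partial functions from $\I$ to $2$. Each $h\in\FF(\I)$ determines a \emph{Boolean combination} $\I^h=\bigcap_{A\in{\rm dom}(h)}A^{h(A)}$, where $A^0=A$ and $A^1=\omega\setminus A$. The family $\I$ is \emph{independent} if all its Boolean combinations are infinite, and $\mfi$ is the least size of a maximal independent family. The \emph{reaping number} $\mfr$ is the least size of a family $\mathcal R\subseteq[\omega]^\omega$ such that no single set splits every member of $\mathcal R$. If we ask instead that for any countably many sets some member of $\mathcal R$ is split by none of them, we obtain $\mfr_\sigma$. In $\ZFC$ we have $\mfr,\mfd\leq\mfi$ and $\mfr\leq\mfr_\sigma$, and $\mfr_\sigma$ has uncountable cofinality. See \cite{Blass} for background.

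\emph{Selective} independent families, defined in Section 2, are maximal in a particularly robust way. Shelah built them under $\CH$ on the way to the consistency of $\mfi<\mfu$ \cite{Sh92}. Perron, with selectivity phrased in terms of functions on $\omega$, showed that their generic existence is equivalent to ${\rm cov}(\mathcal M)=\cc$ \cite{Perron}. Our starting point is the theorem of Fischer and Switzer \cite{FSw} that a finite support iteration of Mathias forcing, relative to suitable diagonalization filters, adds a selective independent family. They deduce that such a family can have any size $\kappa\leq\cc$ \emph{of uncountable cofinality}, and that it can be a witness to $\mfi=\kappa$ when $\kappa$ is \emph{regular}.

We remove both restrictions on $\kappa$. Doing so involves some well known problems. Maximal independent families of size $\aleph_\omega$ were added by Fischer and Shelah \cite{FSh}, and $\mathfrak a=\aleph_\omega$ is consistent by Brendle \cite{Br03}. To our knowledge, however, it has remained open whether $\mfi$ or $\mfr$ can have countable cofinality, as has Vojt\'a\v s's question whether $\mfr=\mfr_\sigma$. For the two questions on $\mfr$ see \cite{Blass,Br98,Sh14}. We answer all three.

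\begin{theorem}[see Theorem \ref{range} below]\label{first}
If $\ZFC$ is consistent, then so is $\ZFC$ together with
$$\mfd=\aleph_1<\mfr=\mfi=\aleph_\omega<\mfr_\sigma=\cc=\aleph_{\omega+1}$$
and the existence of a selective independent family of size $\aleph_\omega$.
\end{theorem}

The model is not obtained by an iteration. We add the whole family at once, with a forcing guided by a \emph{Noetherian cover} of a cardinal $\mu$. This is a well-founded, locally countable, cofinal lattice of countable subsets of $\mu$ (Definition \ref{cover}). Our main result is the following.

\begin{theorem}\label{main}
Assume $\CH$. Let $\aleph_1\leq\kappa\leq\mu=\mu^{\aleph_0}$ be cardinals, suppose that $\mu$ has a Noetherian cover, and let $\U$ be a selective ultrafilter. Then some proper, $\omega^\omega$-bounding, $\aleph_2$-c.c.\ forcing notion forces that:
\begin{enumerate}
\item there is a selective independent family of size $\kappa$ whose density filter is generated by $\U$;
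\item $\mfr=\mfi=\kappa$ and $\cc=\mu$.
\end{enumerate}
\end{theorem}

Noetherian covers are supplied by a preliminary collapse. Below $\aleph_{\omega_1}$ this needs no large cardinals. After collapsing an inaccessible they exist for every $\mu$, so that every pair of values of $\mfi$ and $\cc$ allowed by $\aleph_1\leq\mfi\leq\cc$ and K\"onig's theorem is realized with a selective witness.

Here is the idea. The forcing adds $\kappa$ partitions of $\omega$, and its conditions are continuous self-maps of a product space. For each $b$ in the cover, the output of a condition on $b$ may use only finitely much of the input outside $b$. This makes the partition with index $\eta\notin b$ yield a set which splits all infinite sets read from $b$, so $\mfr\geq\kappa$. On the other hand, well-foundedness of the cover leaves enough room to tie infinitely many coordinates together. This lets us decide any given real, modulo $\U$, on a piece of finitely many of the partitions, so $\mfi\leq\kappa$.

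Section 2 collects preliminaries. Section 3 proves the partition theorem behind the last step. Section 4 proves Theorem \ref{main}, and Section 5 constructs the covers and derives the consistency results. We end with some questions.

\section{Preliminaries}

An independent family $\I$ is \emph{densely maximal} if for all $X\subseteq\omega$ and $h\in\FF(\I)$ some $h'\supseteq h$ makes one of $\I^{h'}\cap X$ and $\I^{h'}\setminus X$ finite. Such a family is maximal. Its \emph{density filter} $\fil(\I)$ consists of those $X$ such that every $h\in\FF(\I)$ has an extension $h'$ with $\I^{h'}\subseteq^*X$.

All filters contain the cofinite sets. A filter is a \emph{$P$-filter} if it contains a pseudointersection of each of its countable subsets. It is a \emph{$Q$-filter} if for each partition of $\omega$ into finite sets it contains a set meeting every piece at most once.

\begin{definition}
An independent family $\I$ is \emph{selective} if it is densely maximal and $\fil(\I)$ is both a $P$-filter and a $Q$-filter.
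\end{definition}

We will construct the density filter first and extract the family from it. Let $\Gamma=[\omega]^{<\omega}$, and let $\Fn(\kappa,\Gamma)$ be the poset of finite partial functions from $\kappa$ to $\Gamma$.

\begin{lemma}\label{family}
Let $\kappa$ be infinite and let $\F$ be a filter with a base of size at most $\kappa$. Given $A:\kappa\times\omega\to\Gamma$ and $\rho\in\Fn(\kappa,\Gamma)$, put
$$L_\rho=\{n\mid A(\eta,n)=\rho(\eta)\text{ for all }\eta\in{\rm dom}(\rho)\}.$$
Suppose that every $L_\rho$ is $\F$-positive, and that every $\F$-positive set includes $L_\rho\cap W$ for some $\rho$ and some $W\in\F$. Then $\F=\fil(\I)$ for a densely maximal independent family $\I$ of size $\kappa$.
\end{lemma}

\begin{proof}
The map $\rho\mapsto[L_\rho]$ is a dense embedding into $P(\omega)/\F$. This algebra is complete. Indeed, given a subset of it, take a maximal antichain of conditions $\rho$ such that $[L_\rho]$ is either below a member of the subset or incompatible with all its members. These $L_\rho$ are pairwise disjoint, and the union of those of the first kind represents the supremum. So $P(\omega)/\F$ is the Cohen algebra on $\kappa$ generators, and there are sets $B_\alpha$, $\alpha<\kappa$, whose classes freely generate a dense subalgebra.

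List a base of $\F$ as $\langle W_\alpha\mid\alpha<\kappa\rangle$ with each member occurring infinitely often, and let $\I=\{B_\alpha\cap W_\alpha\mid\alpha<\kappa\}$. All Boolean combinations of $\I$ are $\F$-positive. If $\I^h\cap X$ is $\F$-positive, then $\I^{h'}\cap W\subseteq X$ for some $h'\supseteq h$ and $W\in\F$. Intersecting with an unused $B_\alpha\cap W_\alpha\subseteq W$ gives $h''\supseteq h$ with $\I^{h''}\subseteq X$. This proves dense maximality and $\F\subseteq\fil(\I)$. If $X\notin\F$, it gives a Boolean combination disjoint from $X$, so $X\notin\fil(\I)$.
\end{proof}

We use the following standard property of selective ultrafilters.

\begin{fact}[Grigorieff \cite{Gr}]\label{tree}
Let $\U$ be a selective ultrafilter and let $T\subseteq\omega^{<\omega}$ be a nonempty tree such that $\{n\mid t^\frown n\in T\}\in\U$ for all $t\in T$. Then $T$ has a branch whose range is in $\U$.
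\end{fact}

\begin{definition}\label{cover}
A \emph{Noetherian lattice} on a set $S$ is a family of subsets of $S$ which contains all finite sets, is closed under finite unions and intersections, and has no infinite strictly decreasing sequence. A \emph{Noetherian cover} of $\mu$ is a Noetherian lattice $\K$ on $\mu$, consisting of countable sets, such that every countable subset of $\mu$ is included in a member of $\K$ and every member of $\K$ has only countably many subsets in $\K$.
\end{definition}

In particular a Noetherian cover is a cofinal Kurepa family in the sense of \cite{Tod}.

\section{A Partition Theorem for Noetherian Lattices}

In this section $S=\{t_l\mid l<\omega\}$ is a countable set, and $\{c_l\mid l<\omega\}$ is a countable Noetherian lattice on $S$ which contains $S$. We call its members \emph{closed}. Each $t\in S$ carries a countable alphabet with a distinguished default letter. For $T\subseteq S$ let $D_T$ be the countable set of all assignments of letters to the points of $T$ which take the default value at all but finitely many points. A \emph{cylinder} is the set of all members of $D_T$ extending a given finite assignment. The cylinders generate the topology of $D_T$.

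A map $g:D_T\to D_T$ \emph{respects} a set $c$ if $g(y)\res c$ is determined by $y\res c$. Let $\mathcal P_r(T)$ be the monoid of all $g$ which respect $c_l$ for all $l<r$ and do not change the letter at any $t_l\in T$ with $l<r$.

\begin{theorem}\label{HL}
For every $\chi:D_S\to2$ there are a cylinder $V$ and $\varepsilon<2$, with $V=D_S$ if $\varepsilon=0$, such that for every finite $F\subseteq V$ and every $r$ some $g\in\mathcal P_r(S)$ satisfies $\chi(g(y))=\varepsilon$ for all $y\in F$.
\end{theorem}

When $S=d\times\omega$ for a finite $d$, and the lattice is generated by the $d$ columns and the points, this is a form of the Halpern--L\"auchli theorem \cite{HL}. To make an induction work we prove a version for colorings with values in a dynamical system.

A \emph{system} is a compact metric space $Z$ with a decreasing sequence $\langle\G_r\mid r<\omega\rangle$ of monoids of continuous self-maps. Write $z'\preceq z$ if $z'\in\overline{\G_rz}$ for all $r$. Equivalently, $z'=\lim_rG_rz$ for some $G_r\in\G_r$. This is a preorder, and the sets $\{z'\mid z'\preceq z\}$ are compact. By Zorn's lemma there is below each point a \emph{minimal} point $z$, meaning that $z'\preceq z$ implies $z\preceq z'$.

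A set $Y\subseteq Z$ is \emph{stable} if it is topologically closed and $\G_rY\subseteq Y$ for some $r$. Stable sets are downward closed under $\preceq$. Hence a minimal point lies in a stable set as soon as some point below it does. A countable family of stable sets is \emph{attracting} if below every point there is a point of its union. Equivalently, its union contains all minimal points.

A system $Z$ gives rise to two others. The first is the space $K(Z)$ of nonempty compact subsets of $Z$, on which $\G_r$ acts by images. The second is the product space $Z^{D_T}$, whose $r$-th monoid consists of the maps $\chi\mapsto G\circ\chi\circ g$ with $G\in\G_r$ and $g\in\mathcal P_r(T)$. If $V$ is a cylinder and $Y$ is stable, then
$$[V,Y]=\{\chi\in Z^{D_T}\mid\chi[V]\subseteq Y\}$$
is stable.

\begin{lemma}\label{overwrite}
If $O$ is a dense open subset of a cylinder $V\subseteq D_T$, $F\subseteq V$ is finite and $r<\omega$, then $g[F]\subseteq O$ for some $g\in\mathcal P_r(T)$.
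\end{lemma}

\begin{proof}
Let $E\subseteq T$ be finite and contain the points defining $V$ and all $t_l\in T$ with $l<r$. Treating the members of $F$ in turn, find one finite assignment $u$ outside $E$ such that for every $y\in F$ the cylinder of $(y\res E)\cup u$ is included in $O$. Let $g$ overwrite its argument by $u$. This map respects every set.
\end{proof}

\begin{proposition}\label{dyn}
Let $T\subseteq S$. For every system $Z$, attracting family $\mathcal Y$ in $Z$ and cylinder $V_0\subseteq D_T$, the sets $[V,Y]$, for cylinders $V\subseteq V_0$ and $Y\in\mathcal Y$, form an attracting family in $Z^{D_T}$.
\end{proposition}

\begin{proof}
We prove this for all $T\subseteq c$, by induction on the closed set $c$.

\medskip
\noindent\underline{Case 1:} $|c|\leq1$. Pick $y\in V_0$. Then $\{y\}$ is a cylinder. Given $\chi$, choose $G_r\in\G_r$ such that $G_r\chi(y)$ converges to a point of some $Y\in\mathcal Y$. Any cluster point of $\langle G_r\circ\chi\rangle$ is below $\chi$ and lies in $[\{y\},Y]$.

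\medskip
\noindent\underline{Case 2:} $c$ is the union of two smaller closed sets. Partition $T$ into sets $T^0$ and $T^1$ for which the proposition is known. Apply it for $T^1$ to $Z$, and then for $T^0$ to the system $Z^{D_{T^1}}$ with the attracting family just obtained. This suffices, because $Z^{D_T}=(Z^{D_{T^1}})^{D_{T^0}}$, and $g^0\times g^1\in\mathcal P_r(T)$ whenever $g^0\in\mathcal P_r(T^0)$ and $g^1\in\mathcal P_r(T^1)$.

\medskip
\noindent\underline{Case 3:} Otherwise. Put
$$T_j=T\cap\Big(\{t_l\mid l<j\}\cup\bigcup\{c_l\mid l<j,\ c\nsubseteq c_l\}\Big).$$
These sets increase to $T$. Each lies in a proper closed subset of $c$, so the proposition holds for it. Write members of $D_T$ as pairs $(y,y')\in D_{T_j}\times D_{T\setminus T_j}$. For $l<j$ either $T\subseteq c_l$ or $T\cap c_l\subseteq T_j$. Therefore
\begin{equation}\label{far}
(y,y')\mapsto(g(y),h(y))\text{ is in }\mathcal P_j(T)\text{ for every }g\in\mathcal P_j(T_j)\text{ and every function }h.
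\end{equation}
Let $\chi\in Z^{D_T}$ be minimal.

\begin{claim}\label{dich}
Let $Y\subseteq Z$ be stable and let $V\subseteq D_T$ be a cylinder. Either $\chi[V]\subseteq Y$, or $\chi[V']\subseteq Y'$ for some cylinder $V'\subseteq V$ and some stable $Y'$ disjoint from $Y$.
\end{claim}

\begin{proof}[Proof of Claim \ref{dich}]
Suppose that the second alternative fails. Then $Y\neq\emptyset$. Let $O_r$ be the open $2^{-r}$-neighborhood of $Y$, and let $Y_r=\{z\mid\G_rz\cap O_r=\emptyset\}$. Each $Y_r$ is stable and disjoint from $Y$. In $K(Z)$ consider the stable sets
$$H=\{C\mid C\cap Y\neq\emptyset\},\qquad H_r=\{C\mid C\subseteq Y_r\}\quad(r<\omega).$$
They form an attracting family. Indeed, if $C$ is in no $H_r$, choose $G_r\in\G_r$ with $G_r[C]\cap O_r\neq\emptyset$. Then any cluster point of $\langle G_r[C]\rangle$ is in $H$.

Let $j$ be so large that $V=V^j\times D_{T\setminus T_j}$ for a cylinder $V^j\subseteq D_{T_j}$. Define $\chi_j:D_{T_j}\to K(Z)$ by
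$$\chi_j(y)=\overline{\{\chi(y,y')\mid y'\in D_{T\setminus T_j}\}}.$$
Take a minimal $\psi\preceq\chi_j$, say $\psi=\lim_rG_r\circ\chi_j\circ g_r$ with $G_r\in\G_r$ and $g_r\in\mathcal P_r(T_j)$. Let $\chi'$ be a cluster point of $\langle G_r\circ\chi\circ(g_r\times{\rm id})\rangle$. Then $\chi'\preceq\chi$, and $\chi'(y,y')\in\psi(y)$ for all $y,y'$.

Suppose that $\psi$ maps a cylinder $V'\subseteq V^j$ into some $H_r$. Then $\chi'$ lies in $[V'\times D_{T\setminus T_j},Y_r]$, and by minimality so does $\chi$. We have excluded this. So, by the proposition for $T_j$ and $K(Z)$, the set $\psi^{-1}[H]$ includes a dense open subset of $V^j$.

Let $F\subseteq V$ be finite. By Lemma \ref{overwrite} there is $g\in\mathcal P_j(T_j)$ such that $\psi(g(y))$ meets $Y$ for all $(y,y')\in F$. For a sufficiently large $r\geq j$ all the sets $G_r[\chi_j(g_rg(y))]$, $(y,y')\in F$, then meet $O_j$. So we can choose $h$ such that
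$$G_r\chi(g_rg(y),h(y))\in O_j\quad\text{for all }(y,y')\in F.$$
By \eqref{far}, an element of the $j$-th monoid of $Z^{D_T}$ takes $\chi$ to a coloring which maps $F$ into $O_j$. Let $j$ tend to infinity while $F$ increases to $V$. A cluster point of the resulting colorings is below $\chi$ and lies in $[V,Y]$. By minimality $\chi\in[V,Y]$.
\end{proof}

List $\mathcal Y$ as $\{Y^k\mid k<\omega\}$, and suppose that $\chi$ maps no cylinder inside $V_0$ into any $Y^k$. The claim gives cylinders $V_0\supseteq V_1\supseteq\cdots$ and stable sets $Y'_k$ disjoint from $Y^k$ such that $\chi[V_{k+1}]\subseteq Y'_k$. By compactness there is $z\in\bigcap_kY'_k$. Every point below $z$ is in all the $Y'_k$, hence in no $Y^k$. This is impossible, as $\mathcal Y$ is attracting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HL}]
Use the system $Z=2$ with trivial monoids and $\mathcal Y=\{\{0\},\{1\}\}$. Let $\chi^*\preceq\chi$ be minimal. If $\chi^*$ is constantly $1$ on a cylinder $V$, take this $V$ and $\varepsilon=1$. Otherwise $\chi^*$ vanishes on a dense open set, by Proposition \ref{dyn}. By Lemma \ref{overwrite} the zero coloring is then below $\chi^*$, hence below $\chi$, and we take $V=D_S$ and $\varepsilon=0$.
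\end{proof}

\section{The Selectivity and Minimality of the Generic Family}

We now prove Theorem \ref{main}. Assume $\CH$, and fix $\kappa$, $\mu$, $\U$ and a Noetherian cover $\K$ of $\mu$ as in its statement. Let $\Omega$ be the compact product space of all $x:\mu\times\omega\to\Gamma$ with $x(\xi,n)\subseteq n$ for all $\xi$ and $n$. We write $x_\xi$ for the column $x(\xi,\cdot)$, and $x\res b$ for $x\res(b\times\omega)$ when $b\subseteq\mu$.

A \emph{window} is a finite subset of $\mu\times\omega$. A \emph{pattern} on a window $w$ is a restriction $s=x\res w$ of some $x\in\Omega$. We let $[s]=\{x\mid s\subseteq x\}$, and we let $\iota_s:\Omega\to[s]$ overwrite its argument by $s$. For $\eta<\mu$ and $\gamma\in\Gamma$, the \emph{flip} $\sigma_{\eta,\gamma}:\Omega\to\Omega$ replaces each $x(\eta,n)$ by $x(\eta,n)\sd(\gamma\cap n)$ and leaves the other columns alone. Thus $\sigma_{\eta,\{k\}}$ changes exactly the entries $(\eta,n)$ with $n>k$, and it changes the parity of their sizes.

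We say that a map $\Phi:\Omega\to\Omega$
\begin{itemize}
\item \emph{respects} $(b,w)$ if $\Phi(x)\res b$ is determined by $x\res b$ and $x\res w$;
\item \emph{fixes} $(\xi,k)$ if $\Phi(x)(\xi,k)=x(\xi,k)$ for all $x$, and fixes a set of pairs if it fixes each of them;
\item \emph{commutes with} $(\eta,k)$ if $(\Phi\sigma_{\eta,\{k\}}x)_\eta=(\sigma_{\eta,\{k\}}\Phi x)_\eta$ for all $x$;
\item \emph{preserves} $(\eta,n,\gamma)$ if, for all $x$, $\Phi(x)(\eta,n)=\gamma$ exactly when $x(\eta,n)=\gamma$;
\item has \emph{support} $a\in\K$ if it respects $(a,\emptyset)$ and fixes $(\mu\setminus a)\times\omega$.
\end{itemize}
If $\Phi$ has support $a$, then it respects $(b,w)$ if and only if it respects $(b\cap a,\,w\cap(a\times\omega))$.

\begin{definition}
A condition of $\P$ is a pair $(\Phi,N)$, where $N\in[\omega]^\omega$ and $\Phi:\Omega\to\Omega$ is a continuous map with a support, such that:
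\begin{enumerate}
\item[(P1)] for every $b\in\K$ there is a window $w$ such that $\Phi$ respects $(b,w)$;
\item[(P2)] for every $\xi<\mu$ and all but finitely many $k\in N$, $\Phi$ fixes $(\xi,k)$ and, if $\xi<\kappa$, commutes with $(\xi,k)$;
\item[(P3)] for all $\eta<\kappa$ and $\gamma\in\Gamma$, $\Phi$ preserves $(\eta,n,\gamma)$ for $\U$-most $n$.
\end{enumerate}
We put $(\Phi',N')\leq(\Phi,N)$ if $N'\subseteq^*N$ and $\Phi'=\Phi\Psi$ for some $\Psi$ with $(\Psi,N')\in\P$.
\end{definition}

The order is transitive by the last clause of the next lemma.

\begin{lemma}\label{comp}
Let $\Phi,\Psi:\Omega\to\Omega$ be continuous and let $v$ be a window.
\begin{enumerate}
\item If both maps respect $(b,v)$ and $\Psi$ fixes $v$, then $\Phi\Psi$ respects $(b,v)$.
\item Suppose that both maps commute with $(\eta,k)$ and that $\Phi$ respects $(\{\eta\},v)$. If $\Psi$ fixes $v$, or if $k$ is large enough in terms of $\Psi$ and $v$, then $\Phi\Psi$ commutes with $(\eta,k)$.
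\item If $(\Phi,N)$ and $(\Psi,N)$ are conditions, then so is $(\Phi\Psi,N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (1) is immediate. By continuity $\Psi(x)\res v$ is determined by $x\res v'$ for some window $v'$. For (2) let $\sigma=\sigma_{\eta,\{k\}}$. If $\Psi$ fixes $v$, or if $v\cup v'\subseteq\mu\times k$, then $\Psi\sigma x$ and $\sigma\Psi x$ agree on $v$ as well as on column $\eta$. Hence $(\Phi\Psi\sigma x)_\eta=(\Phi\sigma\Psi x)_\eta=(\sigma\Phi\Psi x)_\eta$. For (3), if $\Phi$ respects $(b,v)$ and $\Psi$ respects $(b,w)$, then $\Phi\Psi$ respects $(b,w\cup v')$. Commutation follows from (2), and the other requirements plainly pass to compositions.
\end{proof}

Every $(\iota_s,N)$ is a condition. For $p=(\Phi,N)$ let $p_s=(\Phi\iota_s,N)$. Suppose that $q=(\Phi\Psi,N')$ extends $p$ by means of $\Psi$. If $\Psi$ maps $[t]$ into $[s]$, then $\Psi\iota_t=\iota_s\Psi\iota_t$, so $q_t\leq p_s$. By continuity it follows that for each window $w$ the finite set $\{p_s\mid s\text{ a pattern on }w\}$ is predense below $p$.

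We say that $p$ \emph{reads} a name $\dot\tau$ \emph{by} a function $f$ on $\Omega$ if there is a window $w$ such that $p_{x\res w}\Vdash\dot\tau=f(x)$ for all $x$. The last paragraph gives two facts.
\begin{enumerate}
\item[(R1)] If $p$ reads $\dot\tau$ by $f$, and $q$ extends $p$ by means of $\Psi$, then $q$ reads $\dot\tau$ by $f\Psi$.
\item[(R2)] If $p$ reads $\dot\tau_1,\dots,\dot\tau_m$ by $f_1,\dots,f_m$, then the values of $(\dot\tau_1,\dots,\dot\tau_m)$ forced by extensions of $p$ are exactly the tuples $(f_1(x),\dots,f_m(x))$ for $x\in\Omega$.
\end{enumerate}
A name $\dot X$ for a subset of $\omega$ is read by $f:\Omega\to2^\omega$ if for each $n$ the truth value of $n\in\dot X$ is read by $x\mapsto f(x)(n)$. Such an $f$ is continuous, so $f(x)$ is determined by $x\res b$ for some $b\in\K$.

Let $G\subseteq\P$ be generic. Define $A(\xi,n)=\gamma$ if some $(\Phi,N)\in G$ has $\Phi(x)(\xi,n)=\gamma$ for all $x$. This gives a function $A:\mu\times\omega\to\Gamma$, and each condition $(\Phi,N)$ reads $\dot A(\xi,n)$ by $x\mapsto\Phi(x)(\xi,n)$. We will apply Lemma \ref{family} to $A\res(\kappa\times\omega)$ and the filter generated by $\U$.

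\subsection{Fusion}

The following construction will be used twice. Fix $a\in\K$, an infinite set $a_0=\{\xi_l\mid l<\omega\}\subseteq a$, and $N_{-1}\in[\omega]^\omega$. List the subsets of $a$ that belong to $\K$ as $\{b_l\mid l<\omega\}$, and let $d_j=\{\xi_0,\dots,\xi_j\}$. We build conditions $(\Psi_j,N_j)$ with supports included in $a_0$ and with $N_j\subseteq^*N_{j-1}$. For $i\leq j$ write $\Psi_{i,j}=\Psi_i\Psi_{i+1}\cdots\Psi_{j-1}$, so that $\Psi_{j,j}$ is the identity. Put $k_{-1}=n_{-1}=0$ and $w_{-1}=\emptyset$. Stage $j$ has three steps.

\medskip
\noindent(A) Choose $k_j>k_{j-1}$ in $N_{-1}\cap\dots\cap N_{j-1}$ such that every $\Psi_{i,j}$, $i\leq j$, fixes $(\xi,k_j)$ for $\xi\in d_j$ and commutes with $(\eta,k_j)$ for $\eta\in d_j\cap\kappa$.

\medskip
\noindent(B) Choose a window $w_j=e_j\times m_j\supseteq w_{j-1}$, with $d_j\subseteq e_j\subseteq a_0$ and $m_j>\max(k_j+1,n_{j-1})$, such that the following holds for all $i\leq j$. The map $\Psi_{i,j}$ respects $(b_j,w_j)$ and all $(\{\xi\},w_j)$ with $\xi\in d_j$, and $\Psi_{i,j}(x)\res w_{j-1}$ is determined by $x\res w_j$. Any sufficiently large window of this form will do. Put
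$$R_j=\bigcup_{l\leq j}\big(\{(b_l,w_l)\}\cup\{(\{\xi\},w_l)\mid\xi\in d_l\}\big),\qquad E_j=\{(\eta,k_l)\mid l\leq j,\ \eta\in d_l\cap\kappa\}.$$
Call a map \emph{$j$-admissible} if it fixes $w_j$, respects all members of $R_j$, and commutes with all members of $E_j$.

\medskip
\noindent(C) Choose $n_j>m_j$ and $(\Psi_j,N_j)$ such that $\Psi_j$ is $j$-admissible and every $\Psi_{i,j+1}$, $i\leq j$, preserves $(\eta,n_j,\gamma)$ for all $\eta\in d_j\cap\kappa$ and $\gamma\subseteq j$.

\medskip
By Lemma \ref{comp}, $\Psi_{l,j}$ is $l$-admissible. Applying that lemma again to $\Psi_{i,j}=\Psi_{i,l}\Psi_{l,j}$, we see that for $i\leq l\leq j$
\begin{equation}\label{persist}
\Psi_{i,j}\text{ respects, and commutes with, the pairs put into $R_l$ and $E_l$ at stage }l.
\end{equation}

\begin{lemma}\label{fusion}
Suppose that a fixed rule makes the choices in {\rm(A)} and {\rm(B)}, and at every stage offers, for $\U$-most $n$, a choice in {\rm(C)} with $n_j=n$. Then some run following the rule has these properties, where $N^*=\{k_j\mid j<\omega\}$. For every $i$ the pointwise limit $\Psi_{i,\omega}=\lim_j\Psi_{i,j}$ exists and is $i$-admissible, $(\Psi_{i,\omega},N^*)$ is a condition, $N^*\subseteq^*N_i$, and $\Psi_{i,\omega}=\Psi_{i,j}\Psi_{j,\omega}$ for all $j\geq i$.
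\end{lemma}

\begin{proof}
By Fact \ref{tree} take a run with $\{n_j\mid j<\omega\}\in\U$. For $i\leq j\leq j'$ the map $\Psi_{j,j'}$ fixes $w_j$, so $\Psi_{i,j'}(x)$ agrees with $\Psi_{i,j}(x)$ on $w_{j-1}$. The windows exhaust $a_0\times\omega$, and all other entries are fixed by every map involved. So the limits exist, are continuous, have support $a$, and satisfy the stated equations. Admissibility and \eqref{persist} pass to the limit.

Hence $\Psi_{i,\omega}$ respects every $(b_l,w_l)$. This gives (P1), since for $b\in\K$ the set $b\cap a$ is some $b_l$. For $j\geq i$, the map $\Psi_{i,\omega}=\Psi_{i,j}\Psi_{j,\omega}$ fixes $d_j\times\{k_j\}$, and by \eqref{persist} it commutes with $(\eta,k_j)$ for $\eta\in d_j\cap\kappa$. This gives (P2). Finally $\Psi_{j+1,\omega}$ fixes $d_j\times\{n_j\}$, so $\Psi_{i,\omega}$ preserves the triples named in step (C) of stage $j$. This gives (P3).
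\end{proof}

\subsection{$\P$ Preserves Cardinals}

The next proof shrinks one piece of a condition and passes the change on to the other pieces, much as in Kanovei's treatment of generalized Sacks iterations \cite{Kan}.

\begin{lemma}\label{proper}
Let $M$ be a countable elementary submodel of a large $H(\theta)$ containing the objects above, and let $p\in\P\cap M$. There is $q\leq p$ such that for each dense open $\mathcal D\in M$ there is a window $w$ for which every $q_s$, $s$ a pattern on $w$, extends a member of $\mathcal D\cap M$.

Consequently $\P$ is proper and $\omega^\omega$-bounding, and every name for a subset of $\omega$ is read by densely many conditions.
\end{lemma}

\begin{proof}
Let $p=(\Phi,N_{-1})$, and list the dense open sets in $M$ as $\mathcal D_j$, $j<\omega$. We run the fusion with $a_0=M\cap\mu$ and any $a\in\K$ including $a_0$, choosing each $(\Psi_j,N_j)$ in $M$. Such conditions have supports in $M$, hence included in $a_0$. Suppose that (A) and (B) of stage $j$ are done.

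\begin{claim}\label{piece}
For each $(\Phi',N)\in\P\cap M$ and each pattern $s$ on $w_j$ there is $(\Psi,N')\in\P\cap M$ such that $N'\subseteq^*N$, $\Psi$ is $j$-admissible, and $(\Phi'\Psi\iota_s,N')\in\mathcal D_j$.
\end{claim}

\begin{proof}[Proof of Claim \ref{piece}]
In $M$ take a condition $(\Theta_0,N')$ with $N'\subseteq^*N$ and $(\Phi'\iota_s\Theta_0,N')\in\mathcal D_j$, and a support $a'\supseteq e_j$ of $\Theta_0$. Let $t$ be a pattern on a window $w\subseteq a'\times\omega$ so large that $\Theta_0$ respects $(b,w)$ for each $b$ occurring in $R_j$. Then $\Theta=\iota_s\Theta_0\iota_t$ has support $a'$, maps into $[s]$, and respects $(b,\emptyset)$ for these $b$. Also $(\Phi'\Theta,N')\in\mathcal D_j$.

For $\xi\in a'$ let $v_\xi$ be the set of those members of $w_j$ which lie in $(b\times\omega)\cup v$ for every $(b,v)\in R_j$ with $\xi\in b$. Let $\Gamma_\xi=\{\gamma\mid\gamma\subseteq m_j-1\}$ if $\xi\in d_j\cap\kappa$, and let $\Gamma_\xi=\{\emptyset\}$ otherwise. Define
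$$\Psi(x)_\xi=(\sigma_{\xi,\gamma}\Theta\sigma_{\xi,\gamma}x)_\xi\quad\text{if }\gamma\in\Gamma_\xi\text{ and }\sigma_{\xi,\gamma}x\text{ agrees with }s\text{ on }v_\xi.$$
If there is no such $\gamma$, or if $\xi\notin a'$, let $\Psi(x)_\xi=x_\xi$. For $\xi\in e_j$ we have $\{\xi\}\times m_j\subseteq v_\xi$, so the entry $(\xi,m_j-1)$ shows that $\gamma$ is unique. The definition uses $R_j$ only through its windows and the sets $b\cap a'$. These sets are in $M$, because $a'\in M$ has only countably many subsets in $\K$. Thus $\Psi\in M$.

The map $\Psi$ fixes $w_j$, because in the displayed case $\Theta\sigma_{\xi,\gamma}x$ and $\sigma_{\xi,\gamma}x$ both agree with $s$ on the part of $w_j$ in column $\xi$. It respects each $(b,v)\in R_j$, because for $\xi\in b$ the case distinction uses only $x\res b$ and $x\res v$, while $\Theta$ respects $(b,\emptyset)$. It commutes with each $(\eta,k)\in E_j$, because $\Gamma_\eta$ is a group under $\sd$ containing $\{k\}$, and replacing $x$ by $\sigma_{\eta,\{k\}}x$ replaces $\gamma$ by $\gamma\sd\{k\}$. So $\Psi$ is $j$-admissible.

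Next, $(\Psi,N')$ is a condition with support $a'$. If $\Theta$ respects $(b,w')$ then $\Psi$ respects $(b,w'\cup w_j)$, which gives (P1). The case distinction depends only on $x\res w_j$, so it is unaffected by $\sigma_{\xi,\{k\}}$ for $k\geq m_j$. Each of the finitely many maps $\sigma_{\xi,\gamma}\Theta\sigma_{\xi,\gamma}$, $\gamma\in\Gamma_\xi$, fixes or commutes with $(\xi,k)$ whenever $\Theta$ does. For $n\geq m_j$ it preserves $(\xi,n,\gamma')$ whenever $\Theta$ preserves $(\xi,n,\gamma'\sd\gamma)$. This gives (P2) and (P3).

Finally $\Psi$ equals $\Theta$ on $[s]$, so $(\Phi'\Psi\iota_s,N')=(\Phi'\Theta\iota_s,N')\in\mathcal D_j$.
\end{proof}

Starting from $(\Phi\Psi_{0,j},N_{j-1})$, apply the claim to each pattern on $w_j$ in turn. Let $\Psi_j$ be the composition of the maps obtained, and let $N_j$ be the last set $N'$. A map $\Psi$ which fixes $w_j$ satisfies $\Psi\iota_s=\iota_s\Psi\iota_s$, so later steps only strengthen the pieces already treated. Hence $(\Phi\Psi_{0,j+1}\iota_s,N_j)\in\mathcal D_j\cap M$ for every pattern $s$ on $w_j$. By (P3), $\U$-most $n$ can serve as $n_j$.

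Take a run as in Lemma \ref{fusion} and put $q=(\Phi\Psi_{0,\omega},N^*)$. Since $\Psi_{j+1,\omega}$ fixes $w_j$, we have $q_s\leq(\Phi\Psi_{0,j+1}\iota_s,N_j)$ for all patterns $s$ on $w_j$, as required.

For the last assertion, note that $q$ is $M$-generic, and that it reads every name in $M$ for an integer, leaving only finitely many possible values.
\end{proof}

\begin{lemma}\label{cc}
$\P$ has the $\aleph_2$-c.c.\ and forces $\cc=\mu$.
\end{lemma}

\begin{proof}
Let $(\Phi_\alpha,N_\alpha)$, $\alpha<\omega_2$, be conditions with supports $a_\alpha$. By $\CH$ we may assume that all $N_\alpha$ equal one set $N$, and that the $a_\alpha$ form a $\Delta$-system. Its root $b$ is in $\K$. Replacing $\Phi_\alpha$ by a suitable $\Phi_\alpha\iota_t$ with the same support, we may assume by (P1) that $\Phi_\alpha$ respects $(b,\emptyset)$. It then induces a continuous self-map of the compact metrizable space $\{x\res b\mid x\in\Omega\}$. By $\CH$ there are $\alpha\neq\beta$ which induce the same map.

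Let $\Psi(x)$ agree with $\Phi_\beta(x)$ on the columns in $a_\beta\setminus b$, and with $x$ elsewhere. Define $\Psi'$ symmetrically from $\Phi_\alpha$. Then $(\Psi,N)$ and $(\Psi',N)$ are conditions, and $\Phi_\alpha\Psi=\Phi_\beta\Psi'$. So the two conditions are compatible.

For distinct $\xi,\xi'<\mu$, each condition fixes both $(\xi,k)$ and $(\xi',k)$ for some $k>0$. By (R2) it has an extension forcing $\dot A(\xi,k)\neq\dot A(\xi',k)$. So the columns of $A$ are distinct, and $\cc\geq\mu$. Conversely, each subset of $\omega$ in the extension has a name which is read by some $p\in G$ by some $f$. The set is determined by $p$, $f$ and $G$, and there are only $\mu^{\aleph_0}=\mu$ such pairs $(p,f)$.
\end{proof}

\subsection{Dense Maximality}

Let $\dot L_\rho$, for $\rho\in\Fn(\kappa,\Gamma)$, name the sets defined from $A$ in Lemma \ref{family}.

\begin{lemma}\label{dense}
Let $\dot X$ be a name for a subset of $\omega$ and let $p\in\P$. There are $q\leq p$ and $W\in\U$ such that either $q\Vdash\dot X\cap W=\emptyset$, or $q\Vdash\dot L_\rho\cap W\subseteq\dot X$ for some $\rho$.
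\end{lemma}

\begin{proof}
We may assume that $p=(\Phi,N)$ reads $\dot X$ by $f$, and that $f(x)$ is determined by $x\res a$, where $a\in\K$ is infinite.

\medskip
\noindent\emph{The coloring.} Let $S$ be the disjoint union of $a\times\omega$ and $a\cap\kappa$. Declare closed the sets
$$(b\times\omega)\cup(b'\cap\kappa)\cup E,\qquad b,b'\in\K,\quad b,b'\subseteq a,\quad E\subseteq S\text{ finite}.$$
They form a countable lattice. It is Noetherian: along a decreasing sequence the set of full columns and the trace on $a\cap\kappa$ stabilize, and what remains is finite. The alphabet at $(\xi,n)$ is $P(n)$, the alphabet at $\eta\in a\cap\kappa$ is $\Gamma$, and the default letter is always $\emptyset$.

A member of $D_S$ is then a pair $(u,\ell)$ of finitely supported functions, where $\ell:a\cap\kappa\to\Gamma$ and we regard $u$ as a member of $\Omega$. Let $z(u,\ell)\in\Omega$ be the result of applying all the flips $\sigma_{\eta,\ell(\eta)}$ to $u$. Note that $z(u,\ell)(\eta,n)=\ell(\eta)$ for large $n$. Put
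$$\chi(y)=\lim_{n\to\U}f(z(y))(n),$$
and let $V$ and $\varepsilon$ be given by Theorem \ref{HL}. After shrinking $V$ if $\varepsilon=1$, we can write
$$V=\{(u,\ell)\mid\rho\subseteq\ell\text{ and }z(u,\ell)\in[s]\},$$
where $s$ is a pattern on a window $e\times m\subseteq a\times\omega$ and ${\rm dom}(\rho)=e\cap\kappa$. If $\varepsilon=0$ we take $\rho$ and $s$ empty.

\medskip
\noindent\emph{The fusion.} Call a map \emph{confined} to a window $w$ if it changes only entries in $w$, and its values there are determined by $x\res w$. Such a map forms a condition together with any infinite set. We run the fusion with $a_0=a$ and with $N_j=N\setminus m$ for all $j\geq-1$. Each $\Psi_j$ will be confined to a window $w'_j\subseteq a\times\omega$. In (B) we require in addition that $w_{j+1}\supseteq w'_j$, that $w_0\supseteq e\times m$, and that all values of $\rho$ are subsets of $m_0$.

Consider step (C) of stage $j$, and put $\Lambda=\iota_s\Psi_{0,j}$. This map is confined to $w_j$ and takes values in $[s]$. By \eqref{persist}, and since $k_0\geq m$, it respects all members of $R_j$ and commutes with all members of $E_j$.

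Let $F$ be the finite set of those $(u,\ell)\in D_S$ for which $u$ is supported in $w_j$, and $\ell$ is supported in $e_j\cap\kappa$ with all values included in $m_j+1$. Choose $g\in\mathcal P_r(S)$ such that $\chi\circ g$ has value $\varepsilon$ on $F\cap V$. Here we take $r$ so large that $g$ changes no letter on $w_j\cup(e_j\cap\kappa)$, respects $(b\times\omega)\cup(b\cap\kappa)$ for all $b$ occurring in $R_j$, and respects $\{\eta\}\times\omega$ for all $\eta\in d_j$.

For $\U$-most $n>m_j$ the following hold.
\begin{enumerate}
\item[(i)] $f(z(g(y)))(n)=\varepsilon$ for all $y\in F\cap V$.
\item[(ii)] $z(g(u,\ell))(\eta,n)=\ell(\eta)$ for all $(u,\ell)\in F$ and $\eta\in e_j\cap\kappa$.
\item[(iii)] Every $\Psi_{i,j}$, $i\leq j$, preserves $(\eta,n,\gamma)$ for all $\eta\in d_j\cap\kappa$ and $\gamma\subseteq j$.
\end{enumerate}
Fix such an $n$. To $x\in\Omega$ we assign $y_x=(u_x,\ell_x)\in F$ as follows. For $\eta\in e_j\cap\kappa$ let
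$$\ell_x(\eta)=\begin{cases}x(\eta,n)&\text{if }x(\eta,n)\subseteq m_j,\\ (x(\eta,n)\cap m_j)\cup\{m_j\}&\text{otherwise.}\end{cases}$$
Let $u_x$ be the unique function supported in $w_j$ such that $z(y_x)$ agrees with $\Lambda(x)$ on $w_j$. Choose a window $w'_j\subseteq a\times\omega$ which includes $w_j\cup(e_j\times\{n\})$ and determines $f(\cdot)(n)$. Let $\Psi_j(x)$ agree with $z(g(y_x))$ on $w'_j\setminus w_j$, and with $x$ elsewhere.

We check that this is a legal choice with $n_j=n$. Clearly $\Psi_j$ fixes $w_j$. Let $(b,v)\in R_j$. Then $x\res b$ and $x\res v$ determine $\Lambda(x)\res b$. So they determine $y_x$ on $(b\times\omega)\cup(b\cap\kappa)$, hence $g(y_x)$ on that set, hence $\Psi_j(x)\res b$.

Let $(\eta,k)\in E_j$, and replace $x$ by $\sigma_{\eta,\{k\}}x$. As $k<m_j$, this replaces $\ell_x(\eta)$ by $\ell_x(\eta)\sd\{k\}$. Column $\eta$ of $\Lambda(x)$ undergoes the same flip, so column $\eta$ of $u_x$ does not change. Since $g$ respects $\{\eta\}\times\omega$ and keeps the letter at $\eta$, column $\eta$ of $z(g(y_x))$ undergoes that flip too. So $\Psi_j$ commutes with $(\eta,k)$.

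Finally, by (ii), $\Psi_j(x)(\eta,n)=\ell_x(\eta)$ for $\eta\in e_j\cap\kappa$. So $\Psi_j$ preserves $(\eta,n,\gamma)$ for all $\gamma\subseteq m_j$. Since $m_j>j$, this and (iii) give the remaining requirement of (C).

The point $\Lambda\Psi_j(x)$ agrees with $z(g(y_x))$ on all of $w'_j$. If $x(\eta,n)=\rho(\eta)$ for all $\eta\in{\rm dom}(\rho)$, then $y_x\in V$. So (i) yields, for all $x$,
\begin{equation}\label{color}
x(\eta,n_j)=\rho(\eta)\text{ for all }\eta\in{\rm dom}(\rho)\quad\Longrightarrow\quad f(\iota_s\Psi_{0,j+1}x)(n_j)=\varepsilon.
\end{equation}

\medskip
\noindent\emph{The limit.} Take a run as in Lemma \ref{fusion} and let $q=(\Phi\iota_s\Psi_{0,\omega},N^*)\leq p$. Since $\Psi_{j+1,\omega}$ fixes $e\times\{n_j\}$, the implication \eqref{color} remains true with $\Psi_{0,\omega}$ in place of $\Psi_{0,j+1}$. Let $W\in\U$ be the set of those $n_j$ for which $\Phi\iota_s\Psi_{0,\omega}$ preserves $(\eta,n_j,\rho(\eta))$ for all $\eta\in{\rm dom}(\rho)$. By (R1) and (R2), $q$ forces that the characteristic function of $\dot X$ has value $\varepsilon$ on $\dot L_\rho\cap W$. If $\varepsilon=0$ then $\rho$ is empty and $L_\rho=\omega$, so we are done in either case.
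\end{proof}

\subsection{The Density Filter is a $P$-Filter and a $Q$-Filter}

\begin{lemma}\label{selective}
$\P$ forces that the filter $\F$ generated by $\U$ is the density filter of a selective independent family of size $\kappa$.
\end{lemma}

\begin{proof}
Given $(\Phi,N)$, $\rho$ and $W\in\U$, use (P3) to find $n\in W$ such that $\rho(\eta)\subseteq n$ and $\Phi$ preserves $(\eta,n,\rho(\eta))$ for all $\eta\in{\rm dom}(\rho)$. By (R2) some extension forces $n\in\dot L_\rho$. So each $L_\rho$ is $\F$-positive. By Lemma \ref{dense}, and since $|\U|=\aleph_1\leq\kappa$, Lemma \ref{family} gives a densely maximal independent family $\I$ of size $\kappa$ with $\fil(\I)=\F$.

By properness each countable subset of $\U$ in the extension is included in a countable subset of $\U$ from the ground model. So $\F$ is a $P$-filter. Given a partition of $\omega$ into finite sets in the extension, there is a ground model function $h$ such that the piece containing $n$ lies below $h(n)$ for all $n$, because $\P$ is $\omega^\omega$-bounding. As $\U$ is selective, it contains a set $W$ with $h(n)<n'$ for all $n<n'$ in $W$. This set meets each piece at most once. So $\F$ is a $Q$-filter.
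\end{proof}

\subsection{There are no Smaller Reaping Families}

The splitting reals come from the parity argument familiar from Silver forcing.

\begin{lemma}\label{split}
$\P$ forces $\mfr\geq\kappa$.
\end{lemma}

\begin{proof}
As $\mfr$ is uncountable, it suffices to consider names $\dot X_\alpha$, $\alpha<\lambda$, for infinite subsets of $\omega$, where $\aleph_1\leq\lambda<\kappa$. For each $\alpha$ fix a maximal antichain of conditions which read $\dot X_\alpha$. For each member of it fix a reading function $f$, and $b\in\K$ such that $f(x)$ is determined by $x\res b$. By Lemma \ref{cc} we have chosen at most $\lambda$ countable sets $b$, so some $\eta<\kappa$ lies in none of them. Let $\dot B$ name the set of all $n$ for which $|A(\eta,n)|$ is odd. We show that $\dot B$ is forced to split every $\dot X_\alpha$.

Otherwise there are $\alpha$, $m$ and a condition $q$ which forces $\dot X_\alpha\setminus m\subseteq\dot B$ or forces $(\dot X_\alpha\setminus m)\cap\dot B=\emptyset$. We may assume that $q=(\Phi\Psi,N')$ extends, by means of $\Psi$, a member $(\Phi,N)$ of the $\alpha$-th antichain, with associated $f$ and $b$. Let $\Psi$ respect $(b,w)$. Choose $k>m$ such that $w\subseteq\mu\times k$ and $\Phi\Psi$ commutes with $(\eta,k)$.

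The condition $q$ reads $\dot X_\alpha$ by $f\Psi$, and $\dot X_\alpha$ is forced to be infinite. So there are $x\in\Omega$ and $n>k$ with $f(\Psi x)(n)=1$. The point $x'=\sigma_{\eta,\{k\}}x$ agrees with $x$ on $b\times\omega$ and on $w$, so $f(\Psi x')(n)=1$ as well. But $(\Phi\Psi x)(\eta,n)$ and $(\Phi\Psi x')(\eta,n)$ have sizes of different parity. By (R2), one extension of $q$ forces $n\in\dot X_\alpha\cap\dot B$ and another forces $n\in\dot X_\alpha\setminus\dot B$. This is a contradiction.
\end{proof}

Lemmas \ref{selective} and \ref{split} give $\kappa\leq\mfr\leq\mfi\leq\kappa$ in the extension. With Lemmas \ref{proper} and \ref{cc}, this completes the proof of Theorem \ref{main}.

\section{Selective Witnesses to Arbitrary Values of $\mfi$}

It remains to find ground models with Noetherian covers. We obtain well-foundedness from the choice of representatives modulo finite change, the device used for $\omega$-J\'onsson algebras in \cite{GP}. The counting in case (2) is the usual argument with characteristic functions of submodels.

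\begin{proposition}\label{exists}
Assume $\GCH$, let $\delta\leq\mu$ be cardinals, and suppose that either
\begin{enumerate}
\item $\delta$ is inaccessible, or
\item $\delta=\aleph_2$ and $\mu<\aleph_{\omega_1}$.
\end{enumerate}
Then the Levy collapse ${\rm Col}(\omega,{<}\delta)$ forces $\GCH$, $\delta=\aleph_1$, and that $\mu$ has a Noetherian cover.
\end{proposition}

\begin{proof}
Only the last assertion needs proof. We first find, in the ground model, a cofinal family $\B\subseteq[\mu]^{<\delta}$ which is closed under intersections and well-founded, and each member of which has fewer than $\delta$ subsets in $\B$.

For $y\in\mu^\omega$ let $y^*$ be a chosen representative of its class modulo eventual equality. Define $F_i:\mu^\omega\to\mu$ by $F_i(y)=(0^{i+1}{}^\frown y)^*(i)$. There is no sequence $B_0\supsetneq B_1\supsetneq\cdots$ of sets closed under all the $F_i$. For otherwise pick $y(i)\in B_i\setminus B_{i+1}$. Then
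$$y^*(i)=F_i(y(i+1),y(i+2),\dots)\in B_{i+1}$$
for every $i$, although $y^*(i)=y(i)$ for large $i$.

In case (1) let $\B$ consist of all subsets of $\mu$ of size less than $\delta$ which are closed under the $F_i$. This works because $\delta$ is inaccessible.

In case (2) fix bijections $h_\beta:\beta\to|\beta|$ for $\beta<\mu$. Let $\B$ consist of the sets $B\subseteq\mu$ of size $\aleph_1$ with the following properties: $B$ includes $\omega_1$ and contains every cardinal below $\mu$; it is closed under the $F_i$, under ordinal successor, and under those suprema of countable subsets which are below $\mu$; and it is closed under $h_\beta$ and $h_\beta^{-1}$ for all $\beta\in B$. This family is closed under intersections and well-founded, and it is cofinal by $\CH$.

We claim that $B\in\B$ is determined by the countably many ordinals $\sup(B\cap\nu^+)$, for cardinals $\aleph_1\leq\nu<\mu$. Suppose that $B$ and $B'$ give the same ordinals. We show $B\cap\nu=B'\cap\nu$ by induction on the uncountable cardinals $\nu\leq\mu$. Only the step from $\nu$ to $\nu^+$ needs an argument. The common supremum $\alpha$ of $B\cap\nu^+$ and $B'\cap\nu^+$ has uncountable cofinality, and both sets are $\omega$-closed and unbounded in $\alpha$. So $B\cap B'$ is unbounded in $\alpha$. For $\beta\in B\cap B'$ with $\nu\leq\beta<\alpha$ we have
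$$B\cap\beta=h_\beta^{-1}[B\cap\nu]=h_\beta^{-1}[B'\cap\nu]=B'\cap\beta.$$
The claim follows. For subsets of a fixed member of $\B$, each of the suprema has at most $\aleph_1$ possible values. So each member of $\B$ has at most $\aleph_1^{\aleph_0}=\aleph_1$ subsets in $\B$.

Now pass to the collapse. Let $\B'$ consist of the members of $\B$, the singletons and $\emptyset$, and let $\K$ be the family of finite unions of members of $\B'$. It is a lattice of countable sets, and it is cofinal by the $\delta$-c.c. Each member of $\K$ is included in a member of $\B$, so it has countably many subsets in $\K$.

The family $\B'$ is closed under intersections, and it is still well-founded. We show by induction on $B\in\B'$ that every decreasing sequence in $\K$ of subsets of $B$ stabilizes. Unless it is constant, some term is a finite union of smaller members of $\B'$, and by induction the traces of the sequence on each of these stabilize. So $\K$ is Noetherian.
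\end{proof}

\begin{theorem}\label{range}
Assume $\GCH$.
\begin{enumerate}
\item Let $1\leq\alpha\leq\beta<\omega_1$, with $\beta$ a successor ordinal. In some forcing extension $\mfd=\aleph_1$, $\mfr=\mfi=\aleph_\alpha$, $\cc=\aleph_\beta$, and there is a selective independent family of size $\aleph_\alpha$.
\item Suppose that an inaccessible cardinal is Levy collapsed to $\aleph_1$. In the resulting model let $\kappa\leq\mu$ be any uncountable cardinals with ${\rm cf}(\mu)>\omega$. In some further cofinality preserving extension $\mfd=\aleph_1$, $\mfr=\mfi=\kappa$, $\cc=\mu$, and there is a selective independent family of size $\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) apply Proposition \ref{exists}(2) to the ground model cardinal $\mu=\aleph_{1+\beta}$, which becomes $\aleph_\beta$. For (2) apply Proposition \ref{exists}(1). In both cases the collapsed model satisfies $\GCH$, so $\mu^{\aleph_0}=\mu$ and there is a selective ultrafilter. Now apply Theorem \ref{main}. Its forcing preserves cofinalities, being proper and $\aleph_2$-c.c. It keeps $\mfd=\aleph_1$, being $\omega^\omega$-bounding.
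\end{proof}

Theorem \ref{first} is the case $\alpha=\omega$, $\beta=\omega+1$, since $\mfr\leq\mfr_\sigma\leq\cc$ and $\mfr_\sigma$ has uncountable cofinality.

\section{Conclusion and Open Questions}

We have not removed the inaccessible from Theorem \ref{range}(2). It is used only to produce the covers, so a positive answer to the following would eliminate it.

\begin{question}
Does every infinite cardinal have a Noetherian cover in $L$?
\end{question}

Our separation of $\mfr$ from $\mfr_\sigma$ rests entirely on cofinality.

\begin{question}
Is $\mfr<\mfr_\sigma$ consistent with $\mfr$ regular?
\end{question}

By Shelah \cite{Sh14}, $\mfd\leq\mfr$ whenever $\mfr$ has countable cofinality. In all our models $\mfd=\aleph_1$.

\begin{question}
Is $\mfr=\mfi=\aleph_\omega$ consistent with $\mfd>\aleph_1$? Is $\mfr<\mfi=\aleph_\omega$ consistent?
\end{question}

\end{document}
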